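\documentclass[reqno,12pt]{amsart}

\usepackage{amsfonts,amsthm,amsmath,amssymb,mathrsfs}
\usepackage{hyperref}
\usepackage[margin=3.2cm]{geometry}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{conjK}{Conjecture K}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\renewcommand{\d}{\mathrm{d}}
\renewcommand{\phi}{\varphi}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\cT}{\mathscr{T}}
\newcommand{\cF}{\mathscr{F}}
\newcommand{\cG}{\mathscr{G}}
\newcommand{\cE}{\mathscr{E}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\cQ}{\mathscr{Q}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sC}{\mathsf{C}}
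\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\f}{\mathbf{f}}
\newcommand{\g}{\mathbf{g}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[Free rational points and arithmetic Kakeya]{Free rational points, the arithmetic Kakeya problem and the Batyrev--Manin conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Guided by Peyre's notion of freeness, we show that the arithmetic Kakeya conjecture implies the Batyrev--Manin upper bound for rational points of bounded height on every smooth projective variety over a number field. It also implies that non-free points are negligible, outside a thin set, on every Fano variety of Picard rank one over $\QQ$. The main step is an unconditional structure theorem for tangent lattices.
\end{abstract}


\maketitle

\setcounter{tocdepth}{1}
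\tableofcontents

\section{Introduction}

Throughout this paper a \emph{variety} is smooth, projective and geometrically integral. Let $X$ be a variety over a number field $k$, let $L$ be an ample divisor, and let $H_L$ be an associated exponential height, relative to $k$. For an open subset $U\subset X$ put $N_U(B)=\#\{x\in U(k):H_L(x)\leq B\}$, and write
$$
a(X,L)=\inf\{t>0: K_X+tL \text{ is pseudo-effective}\}.
$$
We use the same notation when $L$ is only big and semiample. Batyrev and Manin \cite{BM} conjectured that for every $\ve>0$ there is a dense open set $U$ with
\begin{equation}\label{eq:BM}
N_U(B)\ll B^{a(X,L)+\ve}.
\end{equation}
(For varieties of general type they predict more, namely that $X(k)$ is not dense. We do not address this.)

For a hypersurface of degree $d<n$ in $\PP^{n-1}_\QQ$ the exponent is $n-d$. Here \eqref{eq:BM} follows from Birch's theorem \cite{birch} when $n>2^d(d-1)$, and recent refinements such as \cite{DW} still need exponentially many variables. The conjecture is also known for many varieties with a large group action \cite{FMT,BT}, but it is open for cubic surfaces, where Salberger \cite{salb} obtains the exponent $12/7$ in place of $1$. Among conditional results, Heath-Brown \cite{HB} reaches $4/3$ for cubic surfaces under a hypothesis on ranks of elliptic curves, and McKinnon \cite{mck} deduces \eqref{eq:BM} for K3 surfaces from Vojta's conjecture.

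Peyre \cite{peyre} has proposed that the distribution of rational points is governed by their tangent lattices. If $X$ is a Fano variety of dimension $r$ over $\QQ$, he defines the freeness of $x\in X(\QQ)$ to be
\begin{equation}\label{eq:free}
\ell(x)=\frac{\max\{r\mu_{\min}(x),0\}}{\log H_{-K_X}(x)},
\end{equation}
where $\mu_{\min}(x)$ is the smallest slope of the tangent lattice. Up to $O(1)$, this slope is minus the logarithm of the largest successive minimum. Browning and Sawin \cite{BS} used the circle method to prove that points of small freeness are negligible on hypersurfaces with $d\geq 3$ and $n>3(d-1)2^{d-1}$. Sawin \cite{sawin} later showed that in general a thin set must still be removed.

Peyre's proposal comes from function fields, where the short vectors of the tangent lattice form the tangent space to a moduli space of curves, and so control its dimension. There is no such moduli space over $\QQ$. Our aim is to show that a conjecture in additive combinatorics can take its place. Let $A_m(N)$ be the least size of a set of integers that contains an $m$-term arithmetic progression with each of the common differences $1,\dots,N$.

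\begin{conjK}
For every $\eta>0$ we have $A_{\lceil N^\eta\rceil}(N)\gg_\eta N^{1-\eta}$.
\end{conjK}

This statement goes back to Bourgain \cite{bour1,bour2}, who showed that it implies the Kakeya conjecture for Minkowski dimension and that it follows from Montgomery's conjecture on large values of Dirichlet polynomials (see also \cite{wolff}). It is also a weak form of the arithmetic Kakeya conjecture of Katz and Tao, as explained by Green and Ruzsa \cite[\S 1]{GR}. Thus either of these two conjectures suffices for the following results.

\begin{theorem}\label{t:BM}
Assume Conjecture K. Then the Batyrev--Manin bound \eqref{eq:BM} holds for every variety $X$ over every number field and every ample divisor $L$.
\end{theorem}

This gives the exponent $n-d+\ve$ for every smooth hypersurface with $n>d$, the exponent $1+\ve$ for cubic surfaces with their lines removed, and the exponent $\ve$ for all K3 surfaces and Calabi--Yau varieties. Our second result is a conditional counterpart of the theorem of Browning and Sawin, which requires no relation between dimension and degree beyond the Fano condition.

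\begin{theorem}\label{t:P}
Assume Conjecture K. Let $X$ be a Fano variety over $\QQ$ of Picard rank one. Then there exist a thin set $\mathcal Z\subset X(\QQ)$ and constants $c,\delta>0$ such that
$$
\#\left\{x\in X(\QQ)\setminus \mathcal Z: \ell(x)<c,~H_{-K_X}(x)\leq B\right\}\ll B^{1-\delta}.
$$
\end{theorem}

Thus, if the Manin--Peyre formula holds outside a thin set containing $\mathcal Z$, it is unaffected by imposing the condition $\ell(x)\geq c$. We stress that Conjecture K is open, and that we obtain no lower bounds or asymptotic formulae.

The two theorems are deduced from a pair of results about tangent lattices. For each variety $W$ over $\QQ$ fix an ample height $H$. Given $w\in W(\QQ)$, let $\tau(w)$ be the number of vectors of length at most $1$ in the tangent lattice at $w$. Conjecture K enters only through the following estimate.

\begin{theorem}\label{t:mass}
Assume Conjecture K. For any variety $W$ over $\QQ$ and any $\ve>0$ we have
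$$
\sum_{\substack{w\in W(\QQ)\\ H(w)\leq B}}\frac{1}{\tau(w)}\ll_{W,\ve} B^{\ve}.
$$
\end{theorem}

If $W$ is Fano and $\ell(w)>0$, then $\tau(w)\asymp H_{-K_W}(w)$. Hence there are $O(B^{1+\ve})$ such points of anticanonical height at most $B$. At a non-free point $\tau(w)$ can be much larger, and most of the paper is devoted to overcoming this.

By a \emph{fibration} we mean a surjective morphism of varieties with geometrically connected fibres. A \emph{family} in $X$ consists of a fibration $f:Y\to S$ of positive relative dimension and a morphism $\pi:Y\to X$, such that $(\pi,f)$ is birational onto its image. Its \emph{members} are the fibres $F$ above points of $S(\QQ)$ along which $f$ is smooth and which $\pi$ maps birationally onto their images. The number $a(F,\pi^*L)$ is the same for all members (see \S\ref{s:leaves}), and we call it the \emph{$a$-invariant} of the family. The next result is unconditional.

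\begin{theorem}\label{t:structure}
Let $X$ be a variety over $\QQ$, let $L$ be ample and let $t>0$. Then there exist finitely many morphisms of varieties $W_j\to X$, finitely many families in $X$ with $a$-invariant at least $t$, and constants $C,\eta>0$, such that all but finitely many $x\in X(\QQ)$ have one of the following properties.
\begin{enumerate}
\item[(a)] The point $x$ is the image of some $w\in W_j(\QQ)$ with
$$
H(w)\leq H_L(x)^C \quad\text{ and }\quad \tau(w)\leq H_L(x)^{t-\eta}.
$$
\item[(b)] We have $x\in \pi(F(\QQ))$ for a member $F$ of one of the families, and the tangent lattice at $x$ contains $\dim F$ independent vectors of length at most $H_L(x)^{-\eta}$.
\end{enumerate}
\end{theorem}

Theorem \ref{t:mass} is proved in \S\ref{s:kakeya}, by observing that the graph of a quadratic map with many zeros contains progressions with many different common differences. For Theorem \ref{t:structure} we pass to the limit along a sequence of points, as in the theory of globally valued fields \cite{GVF}. We then lift the points to auxiliary varieties, so as to destroy as many short tangent vectors as possible. In \S\ref{s:foliation} we show that the surviving vectors define a foliation, and in \S\ref{s:leaves} that its leaves are algebraic and have large $a$-invariant.

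The principle that positive slopes force integrability and algebraic leaves is due to Miyaoka, Bost \cite{bost}, Bogomolov and McQuillan \cite{BMcQ}, and Campana and P\u aun \cite{CP}. It was applied to non-free curves over $\CC$ by Lehmann, Riedl and Tanimoto \cite{LRT}, whose work is the closest geometric analogue of Theorem \ref{t:structure}. In our setting there is no family of curves to deform in, and the short vectors need not come from a subsheaf of the tangent bundle of $X$, so the foliation has to be constructed from the lattices alone.

\section{Tangent lattices and arithmetic progressions}\label{s:kakeya}

Let $\Lambda$ be a Euclidean lattice of rank $r$, with successive minima $s_1(\Lambda)\leq\dots\leq s_r(\Lambda)$. For any fixed $c>0$, Minkowski's second theorem and \cite[Lemma 12.4]{dav} give
\begin{equation}\label{eq:mink}
\det\Lambda\asymp\prod_{j=1}^r s_j(\Lambda),\qquad
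\#\{v\in\Lambda:\|v\|\leq c\}\asymp\prod_{j=1}^r\max\{1,s_j(\Lambda)^{-1}\},
\end{equation}
with implied constants depending only on $r$ and $c$. We write $\tau(\Lambda)$ for the number of vectors of length at most $1$.

Let $\cE$ be a vector bundle on a variety $W$ over $\QQ$. Extend $\cE$ to a vector bundle on a projective model of $W$ over $\ZZ$, and choose a continuous Euclidean metric over $W(\RR)$. Each $w\in W(\QQ)$ extends to an integral point, and so determines a Euclidean lattice $\cE_w$. If $\phi:\cE\to\cE'$ is any map of vector bundles, then spreading out and compactness provide $c\in\NN$ such that
\begin{equation}\label{eq:bounded}
c\,\phi(\cE_w)\subset\cE'_w\quad\text{ and }\quad\|\phi(v)\|\leq c\|v\|
\end{equation}
for all $w$ and $v$. In particular, the choices made only affect $\det\cE_w$, $s_j(\cE_w)$ and $\tau(\cE_w)$ by bounded factors. With the same ambiguity, the construction commutes with pull-backs, sub-bundles, quotients, duals and tensor products. The function $1/\det\cE_w$ is a height associated to $\det\cE$. The tangent lattice is obtained from the tangent bundle $\cT_W$.

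We need one combinatorial fact, due to Green and Ruzsa \cite[Prop.~2.1]{GR}. If a finite set $\Gamma\subset\ZZ$ contains $m$-term progressions with $N$ distinct common differences, then
\begin{equation}\label{eq:GR}
A_m(N)\ll m^3(\log 2N)\,\#\Gamma.
\end{equation}
The same is true for $\Gamma\subset\ZZ^n$, as one sees on applying a sufficiently general linear form. Quadratic functions are a familiar source of small Kakeya sets (see \cite[\S 5]{GR}, for example), and the next argument is a variation on this theme.

\begin{proof}[Proof of Theorem \ref{t:mass}]
Any two ample heights are bounded by powers of each other. After a Veronese embedding we may therefore assume that $W\subset\PP^{n-1}$ is cut out, as a scheme, by integral quadratic forms $\f=(f_1,\dots,f_R)$, and that $H(w)=\|\x\|$ for a primitive vector $\x\in\ZZ^n$ representing $w$. Let $J(\x)$ be the Jacobian matrix of $\f$ and put
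$$
\Lambda_\x=\{\y\in\ZZ^n:J(\x)\y=\mathbf 0\}.
$$
By the Euler sequence, as in \cite[\S 3]{BS}, we may take the tangent lattice to be $\Lambda_\x/\ZZ\x$, with the quotient norm divided by $\|\x\|$.

It suffices to bound the sum $\Sigma$ of $1/\tau(w)$ over the primitive zeros $\x$ of $\f$ with $B/2<\|\x\|\leq B$, and we may suppose that $\Sigma>0$. For such $\x$, the vectors in $\Lambda_\x$ of length at most $2B$ map to tangent vectors of length at most $4$, with fibres of size $O(1)$. By \eqref{eq:mink} there are $O(\tau(w))$ of them. Hence $J(\x)\y$ takes $\gg B^n/\tau(w)$ values as $\y$ runs over integer vectors with $\|\y\|\leq B$. If $N$ is the total number of distinct vectors $(\x,J(\x)\y)$, it follows that
$$
B^n\,\Sigma\ll N\ll B^{2n}.
$$

Let $m=\lceil N^\eta\rceil$ and consider the graph
$$
\Gamma=\{(\z,\f(\z)):\z\in\ZZ^n,~\|\z\|\leq mB\}.
$$
Since $\f(\x)=\mathbf 0$, we have
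$$
(s\x+\y,\f(s\x+\y))=(\y,\f(\y))+s\,(\x,J(\x)\y),
$$
and this lies in $\Gamma$ for $0\leq s<m$. Conjecture K and \eqref{eq:GR} now yield
$$
N^{1-\eta}\ll m^3(\log 2N)(mB)^n.
$$
Thus $\Sigma\ll N/B^n\ll N^{(n+5)\eta}\ll B^{2n(n+5)\eta}$, and $\eta>0$ is arbitrary.
\end{proof}

\section{The geometry of numbers in the limit}\label{s:limit}

Fix a sequence of positive reals $b_i\to\infty$ and a non-principal ultrafilter on $\NN$. The phrase ``almost all $i$'' and all limits in $i$ refer to this ultrafilter, and we identify sequences that agree for almost all $i$. Let $\KK$ be the field of sequences of rational numbers with logarithmic height $O(b_i)$. Note that $\QQ$ is algebraically closed in $\KK$. For a variety $W$ over $\QQ$, a point $w\in W(\KK)$ is a sequence $w_i\in W(\QQ)$ with $\log H(w_i)=O(b_i)$.

If $\cE$ is a vector bundle on $W$, then its fibre $E$ at $w$ is a $\KK$-vector space that comes with the lattices $E_i=\cE_{w_i}$. We call this a \emph{lattice space}. A $\KK$-subspace of $E$ is a sequence of rational subspaces, so that subspaces and quotients of $E$ inherit lattices. They are again lattice spaces, being fibres of the tautological bundles on a Grassmann bundle. A linear map of lattice spaces is \emph{bounded} if \eqref{eq:bounded} holds for almost all $i$, with $c$ independent of $i$. Bounded bilinear maps are defined in the same way. Maps of vector bundles induce bounded maps, and boundedness passes to induced maps on subspaces and quotients.

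On embedding $\cE$ as a sub-bundle of a sum of very ample line bundles, we see that $\log s_j(E_i)=O(b_i)$, and that any sequence of lattice vectors of length $e^{O(b_i)}$ defines an element of $E$. We may therefore set
$$
\mu_j(E)=-\lim\frac{\log s_j(E_i)}{b_i}.
$$
In view of \eqref{eq:mink}, we define
\begin{align*}
\deg E&=\sum_j\mu_j(E)=-\lim\frac{\log\det E_i}{b_i},\\
h^0(E)&=\sum_j\max\{\mu_j(E),0\}=\lim\frac{\log\tau(E_i)}{b_i}.
\end{align*}
The degree of a non-zero vector $v\in E$ is the degree of the line $\KK v$, and $v$ is \emph{positive} if $\deg v>0$. A positive vector can be rescaled to be \emph{short}, by which we mean a sequence of lattice vectors of length at most $1$. Independent vectors attaining the successive minima give a \emph{minimal basis} $v_1,\dots,v_r$ of $E$, with $\deg v_j=\mu_j(E)$.

The basic properties of these notions are as follows.

\begin{lemma}\label{lem:deg}
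Let $E$ be a lattice space and let $E'\subset E$ be a subspace.
\begin{enumerate}
\item[(i)] We have $\deg E=\deg E'+\deg E/E'$, and $\deg E\geq\sum_j\deg v_j$ for any basis $(v_j)$ of $E$.
\item[(ii)] We have $h^0(E)\geq h^0(E')\geq\deg E'$. The positive vectors span a subspace $E^+$ with $h^0(E^+)=\deg E^+=h^0(E)$.
\item[(iii)] If $E'$ is spanned by positive vectors, then $h^0(E/E')\leq h^0(E)-h^0(E')$.
\item[(iv)] If $\phi$ is a bounded linear map and $\beta$ is a bounded bilinear map, then $\deg\phi(v)\geq\deg v$ and $\deg\beta(u,v)\geq\deg u+\deg v$, whenever these values are non-zero.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is the multiplicativity of determinants, together with Hadamard's inequality. For (ii), note that passing to a sublattice cannot decrease the successive minima, and that $E^+$ is spanned by the positive members of a minimal basis. For (iii), apply (i) and (ii) to the inverse image of $(E/E')^+$ in $E$. Part (iv) follows on applying $\phi$ and $\beta$ to primitive lattice vectors.
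\end{proof}

We shall need to measure how many values a linear map takes on short vectors. For any $\KK$-linear map $\omega$ defined on $E$, not necessarily bounded, put
$$
\sigma_E(\omega)=h^0(E)-h^0(\ker\omega).
$$

\begin{lemma}\label{lem:sigma}
Let $\omega,\omega'$ be linear maps defined on $E$.
\begin{enumerate}
\item[(i)] Any linear map $\omega''$ whose kernel contains $\ker\omega\cap\ker\omega'$ satisfies $\sigma_E(\omega'')\leq\sigma_E(\omega)+\sigma_E(\omega')$.
\item[(ii)] If $\phi:E'\to E$ is bounded, then $\sigma_{E'}(\omega\circ\phi)\leq\sigma_E(\omega)\leq h^0(E)$.
\item[(iii)] If $E'\subset E$ is a subspace, then $\sigma_E(\omega)\leq\sigma_{E'}(\omega)+h^0(E)-h^0(E')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $c\geq1$ and let $\mathcal B_i=\{v\in E_i:\|v\|\leq c\}$. Represent $\omega$ by rational linear maps $\omega_i$, and write $\tau_i=\tau(E_i\cap\ker\omega_i)$. By \eqref{eq:mink}, each fibre of $\omega_i$ on $\mathcal B_i$ has $O(\tau_i)$ elements. On the other hand, $\tau_i\,\#\omega_i(\mathcal B_i)\leq\#(\mathcal B_i+\mathcal B_i)\ll\tau(E_i)$. Hence
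$$
\sigma_E(\omega)=\lim\frac{\log\#\omega_i(\mathcal B_i)}{b_i},
$$
whatever the value of $c$. This formula gives (i) and (ii). Part (iii) is the inequality $h^0(\ker\omega)\geq h^0(E'\cap\ker\omega)$.
\end{proof}

A \emph{model} will now mean a variety $W$ over $\QQ$, together with a point $w\in W(\KK)$ lying in no proper closed subset defined over $\QQ$. Evaluation at $w$ embeds $\QQ(W)$ in $\KK$, and we say that $W$ is a model of this subfield. Morphisms of models are required to respect the marked points. By resolution of singularities, every finitely generated subfield of $\KK$ has a model, which can be chosen to admit morphisms to finitely many given models of smaller fields. Similarly, if $G$ is a variety and $g\in G(\KK)$, then a resolution $W\to G$ of the Zariski closure of $g$ is a model. We call it a \emph{model of the point} $g$.

For a model $W$ we write $T_W$ for the fibre of $\cT_W$ at $w$. As a vector space, it consists of the derivations $\QQ(W)\to\KK$. A morphism of models $W\to Z$ induces a bounded surjection $T_W\to T_Z$, through which we view $T_Z^*$ as a subspace of $T_W^*$. A model of a point $g\in G(\KK)$ induces a bounded injection of $T_W$ into the tangent space of $G$ at $g$.

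For a divisor $D$ on a model $W$, let $\deg D$ be the degree of the fibre of $\cO(D)$ at $w$. This is linear in $D$ and compatible with pull-back. Moreover,
\begin{equation}\label{eq:psef}
\deg D\geq0\quad\text{ if $D$ is pseudo-effective.}
\end{equation}
Indeed, the height attached to an effective divisor is bounded below away from its support, which deals with effective $D$. In general we add an arbitrarily small multiple of an ample divisor.

\section{Construction of a foliation}\label{s:foliation}

In this section and the next we fix a model $X$. We shall lift it to other models, in ways that create no new short tangent vectors.

\begin{definition}
A model $W$ with a morphism to $X$ is \emph{rigid} if the kernel of $T_W\to T_X$ contains no positive vector. We put
$$
\theta=\inf\{h^0(T_W):W\text{ is rigid}\}.
$$
\end{definition}

If $W$ is rigid and $W'\to W$ is a morphism such that $T_{W'}\to T_W$ kills no positive vector, then $W'$ is rigid, by Lemma \ref{lem:deg}(iv). This applies to birational morphisms. Furthermore, any two rigid models $W_1,W_2$ are dominated by a third. To see this, take a model $W_3$ of the compositum of their function fields that maps to both. A positive vector in $T_{W_3}$ has non-zero image in $T_{W_1}$ or in $T_{W_2}$. That image is positive, and so survives in $T_X$.

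Hence the union of the function fields of the rigid models is a field $\sR\subset\KK$. Let $Z$ be any model of a subfield of $\sR$. For $\omega\in T_Z^*$ define
$$
\sigma(\omega)=\inf_W\sigma_{T_W}(\omega),
$$
where $W$ runs over the rigid models with a morphism to $Z$. By Lemma \ref{lem:sigma}(ii) this is a decreasing limit over a directed set. It is therefore unchanged when $\omega$ is pulled back to a larger model. Moreover, $\sigma$ is subadditive, by Lemma \ref{lem:sigma}(i), and invariant under non-zero scalars. Thus
$$
N_Z=\{\omega\in T_Z^*:\sigma(\omega)=0\}
$$
is a subspace, and $\sigma$ is constant on its cosets. Let $\cF_Z\subset T_Z$ be the annihilator of $N_Z$.

The point of this definition is that $\sigma$ has a gap. We claim that
$$
\gamma_Z=\inf\{\sigma(\omega):\omega\in T_Z^*\setminus N_Z\}
$$
is positive, where the infimum of the empty set is $\infty$. Indeed, the span of the forms with $\sigma(\omega)<\ve$ is independent of $\ve$ once $\ve$ is small. Each of its elements has $\sigma(\omega)\leq\ve\dim Z$ for all small $\ve$, so this span is $N_Z$. Combining the claim with Lemma \ref{lem:sigma}(iii), we obtain the following criterion.

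\begin{lemma}\label{lem:gap}
Let $0<\ve<\gamma_Z/2$. Let $W\to Z$ be a rigid model and let $V\subset T_W$ be a subspace with $h^0(V)\geq h^0(T_W)-\ve$. If $\omega\in T_Z^*$ and $\sigma_V(\omega)\leq\ve$, then $\omega\in N_Z$.
\end{lemma}

So far $\cF_Z$ is only defined over $\KK$. The next result shows that it can be recorded on a rigid model.

\begin{lemma}\label{lem:key}
Let $0<\ve<\gamma_Z/2$. Then there exist a rigid model $W\to Z$ and a subspace $P\subset T_W$ with the following properties.
\begin{enumerate}
\item[(i)] The space $P$ is spanned by positive vectors, and
$$
h^0(P)\geq h^0(T_W)-\ve,\qquad h^0(T_W/P)\leq\ve.
$$
\item[(ii)] The image of $P$ in $T_Z$ is $\cF_Z$.
\item[(iii)] Let $G\to W$ be the Grassmann bundle of subspaces of $\cT_W$ of dimension $\dim P$. Then any model $W'$ of the point $(w,P)\in G(\KK)$ is rigid.
\end{enumerate}
\end{lemma}

\begin{proof}
For a rigid model $W\to Z$, let $E\subset T_W$ be the inverse image of $\cF_Z$. Applying Lemma \ref{lem:sigma}(i) to a basis of $N_Z$, we can choose $W$ so that $h^0(E)\geq h^0(T_W)-\ve$. Take $P=E^+$. Then Lemma \ref{lem:deg} gives (i), and also shows that $h^0(E/P)=0$. By Lemma \ref{lem:gap}, every form in $T_Z^*$ that vanishes on $P$ lies in $N_Z$. This gives (ii).

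For (iii), suppose that $\xi\in T_{W'}$ is positive and maps to zero in $T_W$. We may assume that $\xi$ is short. The vertical tangent space of $G$ at $(w,P)$ is $\Hom(P,T_W/P)$, and so $\xi$ gives a non-zero bounded map
$$
\nu:P\to T_W/P.
$$
We can describe $\nu$ explicitly. The vector $\xi$ is a derivation $\QQ(W')\to\KK$ vanishing on $\QQ(W)$. Choose a basis of $T_W$ defined over $\QQ(W)$, and let $\xi$ act on coordinates. The space $P$ is defined over $\QQ(W')$, and $\nu(p)$ is the class of $\xi(p)$ for every $p\in P$ defined over this field.

The kernel $A$ of $T_W\to T_Z$ is defined over $\QQ(W)$. Hence $P\cap A$ is spanned by vectors $p$ defined over $\QQ(W')$, and each of these has $\xi(p)\in A\subset E$. It follows that $\nu(P\cap A)\subset E/P$.

Now let $\omega\in N_Z$. It vanishes on $E$, so $\omega\circ\nu$ is a linear form on $P$ that vanishes on $P\cap A$. It is therefore the restriction to $P$ of some $\omega'\in T_Z^*$. Since $\nu$ is bounded, Lemma \ref{lem:sigma}(ii) gives
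$$
\sigma_P(\omega')\leq h^0(T_W/P)\leq\ve.
$$
Thus $\omega'\in N_Z$ by Lemma \ref{lem:gap}, whence $\omega\circ\nu=0$. As this holds for all $\omega\in N_Z$, we have $\nu(P)\subset E/P$. But $P$ is spanned by positive vectors and $E/P$ contains none. Hence $\nu=0$, which is a contradiction.
\end{proof}

By (ii) and (iii), the spaces $\cF_Z$ and $N_Z$ are defined over $\sR$. Let $\Omega=\Omega^1_{\sR/\QQ}$, so that $\Omega\otimes_\sR\KK$ is the union of the spaces $T_Z^*$. Then the union of the spaces $N_Z$ is $N\otimes_\sR\KK$ for an $\sR$-subspace $N\subset\Omega$, and it meets each $T_Z^*$ in $N_Z$. We proceed to show that $N$ satisfies the Frobenius integrability condition.

\begin{lemma}\label{lem:frob}
We have $\d N\subset N\wedge\Omega$.
\end{lemma}

\begin{proof}
Let $\omega\in N$ and choose $Z$ so that $\omega$ is a rational $1$-form on $Z$. It suffices to prove that $\d\omega$ vanishes on $\cF_Z\times\cF_Z$, since then $\d\omega$ lies in $N_Z\wedge T_Z^*\subset(N\wedge\Omega)\otimes_\sR\KK$. Take $\ve,W,P,G,W'$ as in Lemma \ref{lem:key}. Let $V$ be the kernel of the bounded map $T_{W'}\to T_W/P$. Then $h^0(V)\geq h^0(T_{W'})-\ve$, by Lemma \ref{lem:sigma}(ii).

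Let $\cQ$ be the tautological quotient bundle on $G$ and let $\vartheta:\cT_G\to\cQ$ be the natural surjection. For local sections $u,v$ of $\ker\vartheta$, the expression $\vartheta([u,v])$ is $\cO_G$-bilinear. It therefore defines a map of vector bundles, which induces a bounded bilinear map
$$
\beta:V\times V\to T_W/P.
$$
In a local trivialisation of $\cQ$, write $\vartheta=(\vartheta_1,\dots,\vartheta_q)$. Since $\omega$ vanishes on $P$, its pull-back to $W'$ is $\sum_j\lambda_j\vartheta_j$, with $\lambda_j\in\QQ(W')$. The forms $\vartheta_j$ vanish on $V$, and $\d\vartheta_j(u,v)=-\vartheta_j([u,v])$ on $\ker\vartheta$. Hence
$$
\d\omega(u,v)=-\omega(\beta(u,v))\qquad(u,v\in V).
$$

Let $u\in V$ be short, with image $\bar u\in T_Z$. Then $\beta(u,\cdot)$ is bounded, so the form $\d\omega(\bar u,\cdot)\in T_Z^*$ has $\sigma_V$ at most $h^0(T_W/P)\leq\ve$. By Lemma \ref{lem:gap} it lies in $N_Z$. Consequently, for each $z\in\cF_Z$, the form $\d\omega(\cdot,z)\in T_Z^*$ vanishes on $V^+$. A second application of Lemma \ref{lem:gap} places this form in $N_Z$, and so it vanishes on $\cF_Z$.
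\end{proof}

Let $r=\dim\cF_X$. If $r=0$ and we take $Z=X$ in Lemma \ref{lem:key}, then rigidity forces $P=0$, whence $\theta=0$. \emph{From now until the end of \S\ref{s:leaves} we assume that $\theta>0$.} Thus $r\geq1$, and $\gamma=\gamma_X$ is a positive real number.

Choose $t_1,\dots,t_r\in\QQ(X)$ whose differentials form a basis of $T_X^*/N_X$. These differentials are independent in $\Omega/N$. Put
$$
\sR_0=\{g\in\sR:\d g\in N+\sR\,\d t_1+\dots+\sR\,\d t_r\}.
$$
This is a field containing $\QQ(X)$, and the relation
$$
\d g\equiv\sum_{j=1}^r\partial_j(g)\,\d t_j\pmod N
$$
defines derivations $\partial_j:\sR_0\to\sR$. Differentiating this relation and using Lemma \ref{lem:frob}, we find that $\sum_j\d(\partial_jg)\wedge\d t_j=0$ in $\bigwedge^2(\Omega/N)$. By Cartan's lemma, $\d(\partial_jg)\equiv\sum_lc_{jl}\,\d t_l\pmod N$ for a symmetric matrix $(c_{jl})$ over $\sR$. In other words, \emph{the derivations $\partial_1,\dots,\partial_r$ preserve $\sR_0$ and commute.}

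The resulting foliation is positive on every model, uniformly in the model.

\begin{lemma}\label{lem:positive}
Let $Z\to X$ be a model of a subfield of $\sR_0$. Then $\partial_1,\dots,\partial_r$ form a basis of $\cF_Z$, and
$$
\mu_r(\cF_Z)\geq\gamma,\qquad\deg\cF_Z\geq\theta.
$$
\end{lemma}

\begin{proof}
The forms $\d t_j$ are a basis of $T_Z^*/N_Z$. This gives the first assertion and shows that $\gamma_Z=\gamma$. Take $\ve,W,P$ as in Lemma \ref{lem:key}. Let $\omega\in T_Z^*$ vanish on the first $r-1$ members of a minimal basis of $\cF_Z$, but not on the last. Then Lemma \ref{lem:sigma} yields
$$
\gamma\leq\sigma(\omega)\leq\sigma_P(\omega)+\ve\leq\sigma_{\cF_Z}(\omega)+\ve=\max\{\mu_r(\cF_Z),0\}+\ve.
$$
Letting $\ve\to0$, we obtain $\mu_r(\cF_Z)\geq\gamma$. In particular $h^0(\cF_Z)=\deg\cF_Z$. Since $W$ is rigid, the kernel of $P\to\cF_Z$ has no positive vector. Hence Lemma \ref{lem:sigma}(ii) gives $\theta-\ve\leq h^0(P)\leq h^0(\cF_Z)$, and we let $\ve\to0$ once more.
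\end{proof}

\section{Identification of the leaves}\label{s:leaves}

Let $\sC\subset\sR_0$ be the field of elements killed by $\partial_1,\dots,\partial_r$. Our first task is to show that the leaves of the foliation are algebraic. The proof is a form of the slope method of Bost \cite{bost}.

\begin{lemma}\label{lem:algebraic}
The compositum of $\sC$ and $\QQ(X)$ has transcendence degree $r$ over $\sC$.
\end{lemma}

\begin{proof}
The functions $t_1,\dots,t_r$ are algebraically independent over $\sC$, since a relation of least degree could be differentiated. For the upper bound, embed $X$ in a projective space and put $h=\deg\cO_X(1)\geq 0$. Let $g_1,\dots,g_M$ be monomials of degree at most $e$ in the affine coordinates that are linearly independent over $\sC$. It suffices to prove that $M\ll e^r$ as $e\to\infty$.

Write $\g=(g_1,\dots,g_M)$. Let $U_j$ be the span of the vectors $\partial^I\g$, where $I$ runs over multi-indices with $|I|\leq j$, and put $U_{-1}=0$. These spaces stabilise by the time $j=M$. The annihilator of $U_M$ in $\sR_0^M$ is then preserved by the derivations. If it were non-zero, it would contain a vector of minimal support with one entry equal to $1$. The derivatives of this vector have smaller support, so they vanish, and we would obtain a linear relation over $\sC$. Hence $U_M$ is the whole space.

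We now regard each $U_j$ as a subspace of $\KK^M$, with its standard lattice. Choose a model $Z\to X$ of a subfield of $\sR_0$ containing the entries of $\partial^I\g$ for $|I|\leq M$, on which each $U_j$ defines a morphism to a Grassmannian. The differential of this morphism is a bounded bilinear map $T_Z\times U_j\to\KK^M/U_j$, which takes $(\partial_l,\partial^I\g)$ to the class of $\partial_l\partial^I\g$. It induces a bounded bilinear map
$$
\cF_Z\times U_j/U_{j-1}\to U_{j+1}/U_j,
$$
whose values span the target.

By Lemma \ref{lem:positive}, $\cF_Z$ is spanned by vectors of degree at least $\gamma$. Moreover $\deg U_0\geq-eh$, since the entries of $\g$ are monomials of degree at most $e$. Induction and Lemma \ref{lem:deg}(iv) show that $U_j/U_{j-1}$ is spanned by vectors of degree at least $j\gamma-eh$. Writing $n_j=\dim U_j/U_{j-1}$, we deduce from Lemma \ref{lem:deg}(i) that
$$
0=\deg\KK^M\geq\sum_jn_j(j\gamma-eh).
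$$
Since $\sum_jn_j=M$, it follows that $\dim U_J\geq M/2$ for $J=\lfloor2eh/\gamma\rfloor$. But $\dim U_J\leq(J+1)^r$, which completes the proof.
\end{proof}

We now record two results from complex geometry. Let $f:Y\to S$ be a fibration of complex varieties, and let $M$ be a semiample divisor on $Y$ which is big on the general fibre $F$. Write $K_f$ for the canonical class of the foliation defined by $f$. Thus $-K_f$ is the determinant of the kernel of $\cT_Y\to f^*\cT_S$.

The first result is that $a(F,M)$ is the same for all fibres along which $f$ is smooth. Indeed, $M$ has a smooth semipositive metric. The invariance of twisted plurigenera \cite[Thm.~1]{paun} therefore shows that $\dim H^0(F,pK_F+qM)$ is independent of such a fibre, for all $p,q\in\NN$.

The second result is that
\begin{equation}\label{eq:druel}
K_f+tM\text{ is pseudo-effective for all }t\geq a(F,M).
\end{equation}
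This is a consequence of Viehweg's weak positivity, in the form given by Druel \cite[Prop.~4.1]{druel} (compare \cite[\S 3]{CP}). For a fibration, that result says that $K_f+\Delta$ is pseudo-effective whenever $\Delta$ is an effective $\QQ$-divisor such that $(F,\Delta|_F)$ is log canonical and $\kappa(F,K_F+\Delta|_F)\geq0$. For rational $t>a(F,M)$, Bertini's theorem provides such a divisor $\Delta\sim_\QQ tM$, and \eqref{eq:druel} follows in the limit.

Returning to our model $X$, we can now bound $\theta$ in terms of the leaves.

\begin{lemma}\label{lem:leaves}
Let $L$ be a big and semiample divisor on $X$. Then there exist morphisms of models $f:Y\to S$ and $\pi:Y\to X$, forming a family of relative dimension $r$, whose general fibre $F$ satisfies
$$
\theta\leq a(F,\pi^*L)\deg L.
$$
\end{lemma}

\begin{proof}
By Lemma \ref{lem:algebraic} there is a finitely generated field $k_0\subset\sC$ such that $k_1=k_0\QQ(X)$ has transcendence degree $r$ over $k_0$. Elements of $k_1$ that are algebraic over $k_0$ lie in $\sC$, so we may assume that $k_0$ is algebraically closed in $k_1$. Models $Y$ and $S$ of $k_1$ and $k_0$, with morphisms $f$ and $\pi$, then form a family.

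By the weak toroidalisation theorem of Abramovich, Denef and Karu \cite[Thm.~1.1]{ADK}, we can choose these models so that $f$ is toroidal with respect to strict normal crossings divisors $D_Y$ and $D_S$. This means that $f$ is formally locally a dominant monomial map. In particular, $f^*\Omega_S^1(\log D_S)\to\Omega_Y^1(\log D_Y)$ is injective on every fibre. This map factors through $\Omega_Y^1(\log D)$, where $D\subset D_Y$ is the reduced inverse image of $D_S$. Hence
$$
\cG^*=\Omega_Y^1(\log D)/f^*\Omega_S^1(\log D_S)
$$
is the dual of a vector bundle $\cG$ of rank $r$.

Near a point where $D$ is given by $e_1\cdots e_q=0$, a local equation of $D_S$ pulls back to $u\,e_1^{m_1}\cdots e_q^{m_q}$, with $u$ a unit and $m_j\geq1$. We call $m_j$ the multiplicity of the corresponding component. In $\cG^*$ we have
\begin{equation}\label{eq:log}
m_1\frac{\d e_1}{e_1}+\dots+m_q\frac{\d e_q}{e_q}+\frac{\d u}{u}=0.
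\end{equation}
It follows that $\Omega_Y^1\to\cG^*$ is surjective wherever $q\leq1$, and so outside codimension two. Thus $\det\cG^*=K_f$. Combining \eqref{eq:psef} and \eqref{eq:druel}, we see that the fibre $\cG_y$ at the marked point satisfies
\begin{equation}\label{eq:degG}
\deg\cG_y=-\deg K_f\leq a(F,\pi^*L)\deg L.
\end{equation}

The derivations $\partial_j$ kill $k_0$, so $\cF_Y$ is the kernel of $T_Y\to T_S$. It therefore coincides with $\cG_y$ as a vector space. Its degree may be larger, on account of the points where components of $D$ meet. We shall make this discrepancy small by blowing up.

Fix $m\in\NN$. Suppose that two components of $D$ meet and that their multiplicities have sum less than $2m$. Choose such a pair with least sum and blow up their intersection. This separates the pair. The new components have multiplicity equal to that sum, so every new intersecting pair has a larger sum. After finitely many steps we reach a model $\rho:Y'\to Y$ on which the multiplicities of any two intersecting components of $D'=\rho^{-1}(D)_{\mathrm{red}}$ have sum at least $2m$. Since we have only blown up strata, $\Omega^1_{Y'}(\log D')=\rho^*\Omega^1_Y(\log D)$. Hence the analogue of $\cG$ on $Y'$ is $\rho^*\cG$.

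Let $D''$ be the sum of the components of $D'$ with multiplicity at least $m$. Then $\rho^*f^*D_S-mD''$ is effective, and so $\deg D''\leq(\deg D_S)/m$. At most one component of $D'-D''$ passes through any point. Thus \eqref{eq:log}, applied on $Y'$, shows that $\Omega^1_{Y'}(\log D'')\to\rho^*\cG^*$ is surjective. Equivalently, $\rho^*\cG$ is a sub-bundle of $\cT_{Y'}(-\log D'')$. The natural map of vector bundles
$$
\cT_{Y'}\to\cT_{Y'}(-\log D'')\otimes\cO(D'')
$$
now induces a bounded bijection from $\cF_{Y'}$ onto the fibre of $\rho^*\cG\otimes\cO(D'')$. By Lemma \ref{lem:deg}, a bounded bijection cannot decrease the degree. Hence Lemma \ref{lem:positive} gives
$$
\theta\leq\deg\cF_{Y'}\leq\deg\cG_y+\frac{r\deg D_S}{m}.
$$
We conclude by letting $m\to\infty$ and invoking \eqref{eq:degG}.
\end{proof}

\section{Counting rational points}\label{s:count}

The structure theorem now follows by a compactness argument.

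\begin{proof}[Proof of Theorem \ref{t:structure}]
Up to isomorphism there are countably many morphisms of varieties $W\to X$ over $\QQ$, and countably many families in $X$ with $a$-invariant at least $t$. Enumerate both collections. If the theorem fails, then for each $i$ there is a point $x_i\in X(\QQ)$, with $H_L(x_i)>i$, for which (a) and (b) both fail when we use the first $i$ morphisms, the first $i$ families, $C=i$ and $\eta=1/i$.

Take $b_i=\log H_L(x_i)$ in \S\ref{s:limit}. The sequence $(x_i)$ defines a point of $X(\KK)$. Let $X_0\to X$ be a model of this point. The pull-back of $L$ to $X_0$ is big and semiample, and has degree $1$. We apply \S\S\ref{s:foliation}--\ref{s:leaves} to $X_0$.

If $\theta<t$, there is a model $(W,w)$ over $X_0$ with $h^0(T_W)<t$. For almost all $i$, the point $w_i$ maps to $x_i$ and satisfies $H(w_i)\leq H_L(x_i)^i$ and $\tau(w_i)\leq H_L(x_i)^{t-1/i}$. This contradicts the failure of (a).

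If $\theta\geq t$, then Lemma \ref{lem:leaves} provides a family of relative dimension $r$ with $a$-invariant at least $t$. It is also a family in $X$, since $X_0\to X$ is birational onto its image. The fibres above the rational points of a dense open subset of $S$ are members. As $S$ is a model, $x_i$ is the image of a rational point on a member for almost all $i$. By Lemma \ref{lem:positive}, $T_{X_0}$ contains $r$ independent vectors of degree at least $\gamma$, and $T_{X_0}$ admits a bounded injection into the tangent space of $X$. Hence, for almost all $i$, the tangent lattice at $x_i$ contains $r$ independent vectors of length at most $H_L(x_i)^{-\gamma/2}$. This contradicts the failure of (b).
\end{proof}

For the rest of the paper we assume Conjecture K. We may take $\eta<t$ in Theorem \ref{t:structure}. By Theorem \ref{t:mass}, the number of $x$ with $H_L(x)\leq B$ and property (a) is at most
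\begin{equation}\label{eq:typea}
B^{t-\eta}\sum_j\sum_{\substack{w\in W_j(\QQ)\\H(w)\leq B^C}}\frac1{\tau(w)}\ll B^{t-\eta/2}.
\end{equation}
It remains to understand the points with property (b).

\begin{proof}[Proof of Theorem \ref{t:P}]
Let $L=-K_X$, so that $a(X,L)=1$. Let $\mathcal Z$ be the union of the sets $\pi(F(\QQ))$, over all morphisms of varieties $\pi:F\to X$ that are birational onto their images and satisfy $0<\dim F<\dim X$ and $a(F,\pi^*L)\geq1$. Lehmann, Sengupta and Tanimoto \cite[\S 5]{LST} prove that a single thin set contains the contribution of all those $F$ of smaller dimension whose invariants $(a,b)$ in Manin's conjecture are lexicographically at least those of the Fano variety $X$. Here $b(X)=1$, since $X$ has Picard rank one, while $b(F)\geq1$ always. Hence $\mathcal Z$ is thin.

Apply Theorem \ref{t:structure} with $t=1$. If $x\notin\mathcal Z$ has property (b), then $\dim F=\dim X$. The largest successive minimum of the tangent lattice is then at most $H_L(x)^{-\eta}$, and \eqref{eq:free} gives $\ell(x)\geq\eta/2$, with finitely many exceptions. The theorem follows from \eqref{eq:typea}, with $c=\delta=\eta/2$.
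\end{proof}

For Theorem \ref{t:BM} we must know that a family with large $a$-invariant cannot cover $X$. This is well known, and it is the case $q=1$ of the next result. The general case will allow us to treat number fields by restriction of scalars.

\begin{lemma}\label{lem:cover}
Let $X_1,\dots,X_q$ be complex varieties, with ample divisors $L_j$ such that $a(X_j,L_j)\leq a$. Let $f:Y\to S$ be a fibration and let $\pi_j:Y\to X_j$ be surjective morphisms. Suppose that a very general fibre $F$ is generically finite over its image in $X_1\times\dots\times X_q$. Then $K_F+a\sum_j\pi_j^*L_j$ is pseudo-effective.
\end{lemma}

\begin{proof}
Suppose first that $q=1$. At a general point of $F$, the differential of $\pi_1$ is surjective on $\cT_Y$ and injective on $\cT_F$. The normal bundle of $F$ is trivial. We may therefore choose a trivial sub-bundle of it whose inverse image $\cE\subset\cT_Y|_F$ maps isomorphically to $\pi_1^*\cT_{X_1}$ at that point. As $\det\cE=-K_F$, the class $K_F-\pi_1^*K_{X_1}$ is effective. Finally, $\pi_1^*(K_{X_1}+aL_1)$ is pseudo-effective on $Y$, and hence on a very general fibre.

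Now let $q>1$. After blowing up, the Stein factorisation of $(f,\pi_2,\dots,\pi_q)$ gives fibrations $Y\to Y_1\to S$, with $\pi_2,\dots,\pi_q$ factoring through $Y_1$. Let $g:F\to F_1$ be the induced fibration over a very general point of $S$. The case $q=1$ applies to $Y\to Y_1$ and $\pi_1$. Together with \eqref{eq:druel}, it shows that $K_g+a\pi_1^*L_1$ is pseudo-effective on $F$. (This is trivial if $g$ is birational.) By induction, $K_{F_1}+a\sum_{j\geq2}\pi_j^*L_j$ is pseudo-effective on $F_1$. Lastly, $K_F-g^*K_{F_1}-K_g$ is effective, since $\cT_F\to g^*\cT_{F_1}$ is generically surjective. Adding these three classes on $F$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:BM}]
Let $X'$ be the Weil restriction of $X$ from $k$ to $\QQ$. Then $X'_\CC=X_1\times\dots\times X_q$ is the product of the conjugates of $X$. The sum of the conjugates of $L$ descends to an ample divisor $L'$ on $X'$. Moreover $X'(\QQ)=X(k)$, and $H_{L'}\asymp H_L$ under this identification.

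Apply Theorem \ref{t:structure} to $X'$ and $L'$, with $t=a(X,L)+\ve$. Let $Y\to X'$ be one of the resulting families. If $Y_k\to X'_k\to X$ were surjective, then so would be every $Y_\CC\to X_j$. Lemma \ref{lem:cover} would then bound the $a$-invariant of the family by $a(X,L)<t$, which is impossible. Hence the images of the finitely many varieties $Y_k$ are proper closed subsets of $X$. Let $U$ be the complement of their union. All but finitely many points of $U(k)$ have property (a), and so \eqref{eq:typea} yields $N_U(B)\ll B^{a(X,L)+\ve}$.
\end{proof}

When $k=\QQ$ and $a(X,L)>0$, the set $U$ can be chosen independently of $\ve$. Indeed, Hacon and Jiang \cite{HJ} show that the subvarieties with $a$-invariant greater than $a(X,L)$ lie in a single proper closed subset. This subset contains every point with property (b), whatever the value of $t>a(X,L)$.

\begin{thebibliography}{99}

\bibitem{ADK} D. Abramovich, J. Denef and K. Karu, Weak toroidalization over non-closed fields. {\em Manuscripta Math.} {\bf 142} (2013), 257--271.

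\bibitem{BM} V.V. Batyrev and Yu.I. Manin, Sur le nombre des points rationnels de hauteur born\'e des vari\'et\'es alg\'ebriques. {\em Math. Ann.} {\bf 286} (1990), 27--43.

\bibitem{BT} V.V. Batyrev and Y. Tschinkel, Manin's conjecture for toric varieties. {\em J. Algebraic Geom.} {\bf 7} (1998), 15--53.

\bibitem{GVF} I. Ben Yaacov, P. Destic, E. Hrushovski and M. Szachniewicz, Globally valued fields: foundations. Preprint, 2024.

\bibitem{birch} B.J. Birch, Forms in many variables. {\em Proc. Roy. Soc. Ser. A} {\bf 265} (1962), 245--263.

\bibitem{BMcQ} F. Bogomolov and M. McQuillan, Rational curves on foliated varieties. {\em Foliation theory in algebraic geometry}, 21--51, Springer, 2016.

\bibitem{bost} J.-B. Bost, Algebraic leaves of algebraic foliations over number fields. {\em Publ. Math. IH\'ES} {\bf 93} (2001), 161--221.

\bibitem{bour1} J. Bourgain, Remarks on Montgomery's conjectures on Dirichlet sums. {\em Geometric aspects of functional analysis}, 153--165, Lecture Notes in Math. {\bf 1469}, Springer, 1991.

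\bibitem{bour2} J. Bourgain, On the distribution of Dirichlet sums. {\em J. Anal. Math.} {\bf 60} (1993), 21--32.

\bibitem{BS} T.D. Browning and W. Sawin, Free rational points on smooth hypersurfaces. {\em Comment. Math. Helv.} {\bf 95} (2020), 635--659.

\bibitem{CP} F. Campana and M. P\u aun, Foliations with positive slopes and birational stability of orbifold cotangent bundles. {\em Publ. Math. IH\'ES} {\bf 129} (2019), 1--49.

\bibitem{dav} H. Davenport, {\em Analytic methods for Diophantine equations and Diophantine inequalities}. 2nd ed., Cambridge Univ. Press, 2005.

\bibitem{DW} Y. Diao and L. Wurzinger, Improved bounds in Birch's theorem for forms in many variables. arXiv:2609.00757.

\bibitem{druel} S. Druel, On foliations with nef anti-canonical bundle. {\em Trans. Amer. Math. Soc.} {\bf 369} (2017), 7765--7787.

\bibitem{FMT} J. Franke, Y.I. Manin and Y. Tschinkel, Rational points of bounded height on Fano varieties. {\em Invent. Math.} {\bf 95} (1989), 421--435.

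\bibitem{GR} B. Green and I.Z. Ruzsa, On the arithmetic Kakeya conjecture of Katz and Tao. {\em Period. Math. Hungar.} {\bf 78} (2019), 135--151.

\bibitem{HJ} C.D. Hacon and C. Jiang, On Fujita invariants of subvarieties of a uniruled variety. {\em Algebr. Geom.} {\bf 4} (2017), 304--310.

\bibitem{HB} D.R. Heath-Brown, Counting rational points on cubic surfaces. {\em Ast\'erisque} {\bf 251} (1998), 13--30.

\bibitem{LRT} B. Lehmann, E. Riedl and S. Tanimoto, Non-free sections of Fano fibrations. Preprint, 2023.

\bibitem{LST} B. Lehmann, A.K. Sengupta and S. Tanimoto, Geometric consistency of Manin's conjecture. {\em Compos. Math.} {\bf 158} (2022), 1375--1427.

\bibitem{mck} D. McKinnon, Vojta's conjecture implies the Batyrev--Manin conjecture for K3 surfaces. {\em Bull. Lond. Math. Soc.} {\bf 43} (2011), 1111--1118.

\bibitem{paun} M. P\u aun, Siu's invariance of plurigenera: a one-tower proof. {\em J. Differential Geom.} {\bf 76} (2007), 485--493.

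\bibitem{peyre} E. Peyre, Libert\'e et accumulation. {\em Doc. Math.} {\bf 22} (2017), 1615--1659.

\bibitem{salb} P. Salberger, Uniform bounds for rational points on cubic hypersurfaces. {\em Arithmetic and geometry}, 401--421, London Math. Soc. Lecture Note Ser. {\bf 420}, Cambridge Univ. Press, 2015.

\bibitem{sawin} W. Sawin, Freeness alone is insufficient for Manin--Peyre. arXiv:2001.06078.

\bibitem{wolff} T. Wolff, Recent work connected with the Kakeya problem. {\em Prospects in mathematics}, 129--162, Amer. Math. Soc., 1999.

\end{thebibliography}

\end{document}
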